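\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\nf}{\mathfrak n}
\newcommand{\gf}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\hA}{\widehat A}
\newcommand{\bp}{\bar\psi}
\newcommand{\br}{\mathsf c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\Aug}{Aug}
\DeclareMathOperator{\diag}{diag}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
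\newtheorem{rem}[teo]{Remark}
\newtheorem{nota}[teo]{Notations}

\begin{document}
\title[The augmentation variety of a link]{Calabi-Yau duality and the augmentation variety of a link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the augmentation variety of a link in $\R^3$ is Lagrangian for every value of the parameter $U$, as conjectured by Aganagic, Ekholm, Ng and Vafa. In particular every knot has a three-variable augmentation polynomial, as conjectured by Ng. For $U\neq1$ the proof also yields a duality of Calabi-Yau type with coefficients in the coordinate ring of all augmentations. We then show that the colored HOMFLYPT polynomials parametrize a component of this variety. For a knot, this component can be quantized, to all orders in $q-1$, to an operator annihilating their generating series.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

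Let $L\subset\R^3$ be an oriented link with $r$ components. Its unit conormal bundle is a union of $r$ Legendrian tori in $J^1(S^2)$, whose Chekanov-Eliashberg algebra (C-E algebra) computes the knot contact homology of $L$ \cite{EENS1,EENS2,Ng11}. The coefficient ring is $\Z[\lambda_\alpha^{\pm1},\mu_\alpha^{\pm1},U^{\pm1}]$, $1\leq\alpha\leq r$, so each augmentation to $\C$ determines a point $(\lambda,\mu,U)$ of $(\C^*)^{2r+1}$. The \textit{augmentation variety} $V_L$ is the top-dimensional part of the Zariski closure of these points. For $U\in\C^*$, we denote by $V_L(U)\subset(\C^*)^{2r}$ the Zariski closure of the points $(\lambda,\mu)$ which occur with this value of $U$. The equations are recalled in Section \ref{sec:aug}.

Ng conjectured that for a knot $K$ the variety $V_K$ is a hypersurface, so that it has a defining polynomial $\Aug_K(\lambda,\mu,U)$ \cite[Section 5]{Ng14}. Aganagic, Ekholm, Ng and Vafa \cite{AENV} conjectured more generally that, at fixed $U$, the augmentation variety of a link is Lagrangian for
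\[
\omega=\sum_{\alpha=1}^r d\log\lambda_\alpha\wedge d\log\mu_\alpha .
\]
Our main result proves both conjectures.

\begin{teo}\label{teo:lag}
Let $L$ be an oriented link with $r$ components and let $U\in\C^*$.
\begin{enumerate}
\item All irreducible components of $V_L(U)$ are isotropic, and $\dim V_L(U)=r$. Thus the top-dimensional part of $V_L(U)$ is Lagrangian.
\item If $U\neq1$, the Zariski tangent space of the scheme of augmentations with this value of $U$ maps onto a Lagrangian subspace at every point. Thus every generically reduced component of this scheme has Lagrangian image.
\end{enumerate}
In particular $\dim V_L=r+1$, and $\Aug_K$ exists for every knot $K$.
\end{teo}

One motivation is the work of Legout \cite{Leg}. She showed that, for a horizontally displaceable Legendrian sphere, the duality of linearized contact homology \cite{Sab,EESa} holds with coefficients in the C-E algebra itself, where it becomes a Calabi-Yau structure. A duality of this kind holds over all augmentations at once. For a union of tori it should acquire a boundary term, the first cohomology of the tori, on which the intersection form is $\omega$.

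Several earlier results point in this direction. Relative Calabi-Yau structures give Lagrangian maps of moduli spaces \cite{BD}, and Shende and Takeda \cite{ST} applied this to sheaves constructible along a link, which corresponds to $U=1$; see also \cite{Yeung,KL}. Dimitroglou Rizell and Legout \cite{DL} have announced a relative Calabi-Yau structure for Legendrians with acyclic Rabinowitz complex. The expectation that such structures make augmentation varieties Lagrangian is due to these authors. For knots, the inequality $\dim V_K\geq2$ follows from the work of Diogo and Ekholm \cite{DE}.

The theorem of \cite{Leg} does not apply to conormal tori, and we do not construct its bimodule version here. We work directly with the equations for augmentations, with the parameter $U$ included. For $U\neq1$ we present the scheme of augmentations as the fiber product of two Lagrangians, one depending only on a braid and the other only on $U$. This gives an acyclic self-dual complex over its coordinate ring, which resembles the Rabinowitz bimodule of \cite{Leg}.\\

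Once $V_L$ is known to have the right dimension, we can identify one of its components. For $k\in\Z_{\geq0}^r$ let $H_k(a,q)\in\Q(q)[a^{\pm1}]$ be the unreduced HOMFLYPT invariant of $L$, where the component $\alpha$ has framing $0$ and is colored by the $k_\alpha$-th symmetric power. Set
\[
U=a^{-2},\qquad \Psi(x)=\sum_k a^{-(k_1+\dots+k_r)}H_k(a,q)\,x_1^{k_1}\cdots x_r^{k_r},\qquad
R_\alpha=\frac{\Psi(x_1,\dots,q^2x_\alpha,\dots,x_r)}{\Psi(x)} .
\]

\begin{teo}\label{teo:branch}
The series $R_\alpha$ belong to $\Z[q^{\pm1},U^{\pm1}][[x]]$. At $q=1$ they converge for small $x$, and
\[
\lambda_\alpha=x_\alpha^{-1},\qquad \mu_\alpha=R_\alpha|_{q=1}
\]
parametrizes a Zariski dense subset of an irreducible component of $V_L$. Moreover, all the coefficients of the expansions of the $R_\alpha$ in powers of $q-1$ lie in one finite extension of $\Q(U,x)$.
\end{teo}

For a knot, let $\Aug^0_K$ be the irreducible factor of $\Aug_K$ which defines this component. Let $\hat\lambda$ and $\hat\mu$ act on sequences by $(\hat\lambda h)_k=h_{k+1}$ and $(\hat\mu h)_k=q^{2k}h_k$, and on series by multiplication by $x^{-1}$ and by $x\mapsto q^2x$. Let $P_K(a,q)$ be the HOMFLYPT polynomial, with $aP_+-a^{-1}P_-=(q-q^{-1})P_0$ and value $1$ on the unknot.

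\begin{teo}\label{teo:knot}
Let $K$ be a knot.
\begin{enumerate}
\item If a polynomial $\mathcal D$ in $\hat\lambda,\hat\mu$ over $\Q[q^{\pm1},U^{\pm1}]$ annihilates $(a^{-k}H_k)_{k\geq0}$, then $\Aug_K^0$ divides $\mathcal D|_{q=1}$.
\item There is an operator $\mathcal D=\sum_{j=0}^dc_j\hat\mu^j$, with $c_j\in\Q(U,x)[[q-1]]$, such that $\mathcal D\Psi/\Psi=0$ and $\mathcal D|_{q=1}$ is a power of $\Aug^0_K$, up to a nonzero factor independent of $\mu$.
\item The hypersurface $\Aug_K=0$ has a branch of the form
\[
\mu=U+(U-1)P_K(U^{-1/2},1)\,\lambda+O(\lambda^2).
\]
\end{enumerate}
\end{teo}

Nonzero operators as in (1) exist by \cite{GLL}, and Aganagic and Vafa \cite{AV} conjectured that the minimal one specializes to $\Aug_K$. By (1) the two polynomials always share a canonical factor, so their conjecture holds whenever both are irreducible. By (2) this factor is exactly what perturbation theory at $q=1$ detects. We do not prove that the other factors agree. The formula in (3) was conjectured by Ng \cite[Section 5]{Ng14}. His formulation presupposes that all zeros of $\Aug_K$ near $(0,U,U)$ have the same first order expansion. We prove the formula whenever this is so, but we do not exclude further branches through that point.

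Arguments with holomorphic curves for a statement like Theorem \ref{teo:branch} were proposed in \cite{AENV,EN}, and Ekholm and Shende \cite{ES} identified the colored HOMFLYPT polynomials with curve counts. The closest work is that of Webster and Zaimi \cite{WZ}. They identify the commutative degree $0$ knot contact homology with the classical limit of a difference module introduced by Gaiotto, Kannagi and Sanjurjo \cite{GKS}. From these two papers we take the idea of quantizing Reeb chords as strands of color one joining colored strands. What we add is a recursion which controls the expansion of $\Psi$ itself at $q=1$, to all orders.

\section{Background on a two-cocycle}\label{sec:background}

For invertible $n\times n$ matrices $g,h$ of functions on a complex variety, or with entries in a field extension of $\C$, consider the $2$-form
\[
(g|h)=\tr\big(g^{-1}dg\wedge dh\,h^{-1}\big),
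\]
and set $(g_1|\cdots|g_k)=\sum_{j=1}^{k-1}(g_1\cdots g_j|g_{j+1})$. We follow the notation of \cite{Mellit}.

\begin{lem}\label{lem:cocycle} We have:
\begin{enumerate}
\item $(g|h)+(gh|k)=(g|hk)+(h|k)$, and hence $(\cdots|g|h|\cdots)=(\cdots|gh|\cdots)+(g|h)$.
\item $(g|1)=(1|g)=(g|g^{-1})=0$ and $(h^{-1}|g^{-1})=-(g|h)$.
\item If $g,h$ are block triangular of the same shape, then $(g|h)$ is the sum of the corresponding forms for the diagonal blocks.
\item If $g,h$ are commuting matrices over an algebraically closed field, with joint eigenvalues $(g_i,h_i)$, then $(g|h)-(h|g)=2\sum_i d\log g_i\wedge d\log h_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Both sides of (1) equal $(g|h)+(h|k)+\tr(g^{-1}dg\wedge h\,dk\,k^{-1}h^{-1})$. Points (2) and (3) follow from the definition. By (1), $(\cdot|\cdot)$ is a group cocycle with trivial coefficients, and $(g|h)-(h|g)$ is its value on a $2$-cycle when $gh=hg$. Conjugation acts trivially on group homology, so in (4) we may assume that $g$ and $h$ are upper triangular and apply (3).
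\end{proof}

Let $S=(S_+,S_-)$ be a pair of invertible matrices, and write $XSY=(XS_+Y,XS_-Y)$. We define
\[
\Omega(X,S,Y)=(X|S_-|Y)-(X|S_+|Y).
\]
Lemma \ref{lem:cocycle} (1) gives
$(X'X|S_\pm|YY')+(X'|X)+(Y|Y')=(X|S_\pm|Y)+(X'|XS_\pm Y|Y')$. Taking the difference of these two identities, we obtain
\begin{equation}\label{eq:add}
\Omega(X'X,S,YY')=\Omega(X,S,Y)+\Omega(X',XSY,Y').
\end{equation}

\section{The augmentation variety}\label{sec:aug}

We recall the description of augmentations in terms of a braid $\beta$ with $n$ strands whose closure is $L$.

Let $\Sc$ be the variety of pairs $S=(S_+,S_-)$ where $S_+$ is upper unitriangular and $S_-$ is invertible lower triangular. It has dimension $n^2$. Let $m=\diag(m_1,\dots,m_n)$ be the diagonal of $S_-$, and set
\[
A=S_+-S_-,\qquad \hA=US_+-S_- .
\]
The entries $A_{ij}$ are coordinates on $\Sc$, and $m_i=1-A_{ii}$. To the generators of the braid group and their inverses we associate matrices which differ from the identity only in the rows and columns $k,k+1$, where they are
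\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi^L_{\sigma_k}&=\begin{pmatrix}A_{k+1,k}m_k^{-1}&1\\1&0\end{pmatrix},&
\Phi^R_{\sigma_k}&=\begin{pmatrix}-A_{k,k+1}&1\\1&0\end{pmatrix},\\
\Phi^L_{\sigma_k^{-1}}&=\begin{pmatrix}0&1\\1&-A_{k,k+1}\end{pmatrix},&
\Phi^R_{\sigma_k^{-1}}&=\begin{pmatrix}0&1\\1&m_{k+1}^{-1}A_{k+1,k}\end{pmatrix}.
\end{aligned}
\end{equation}
The braid group acts on $\Sc$ by $S\cdot\beta=\Phi^L_\beta(S)\,S\,\Phi^R_\beta(S)$, where
\begin{equation}\label{eq:chain}
\Phi^L_{\beta\beta'}(S)=\Phi^L_{\beta'}(S\cdot\beta)\Phi^L_\beta(S),\qquad
\Phi^R_{\beta\beta'}(S)=\Phi^R_\beta(S)\Phi^R_{\beta'}(S\cdot\beta).
\end{equation}
This action permutes the $m_i$ according to the permutation of $\beta$.

\begin{defi}
Let $\T$ be the group of invertible diagonal matrices $t=\diag(t_1,\dots,t_n)$. For $(S,t)\in\Sc\times\T$ set $X=t\,\Phi^L_\beta(S)$ and $Y=\Phi^R_\beta(S)\,t^{-1}$. We denote by $Z_U\subset\Sc\times\T$ the subscheme defined by
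\begin{equation}\label{eq:aug}
A=XAY,\qquad \hA=XA,\qquad A=\hA Y .
\end{equation}
\end{defi}

Let $\alpha(i)$ be the component containing the $i$-th strand, and let $n_\alpha$ and $w_\alpha$ be the number of strands and the self-writhe of the component $\alpha$. The diagonal part of the first equation says that $m_i$ depends only on $\alpha(i)$. We define $(\lambda,\mu):Z_U\to(\C^*)^{2r}$ by
\begin{equation}\label{eq:lm}
m_i=\mu_{\alpha(i)},\qquad \prod_{\alpha(i)=\alpha}t_i=\lambda_\alpha\,\mu_\alpha^{w_\alpha}\,U^{-(w_\alpha-n_\alpha+1)/2}.
\end{equation}

\begin{teo}[\cite{EENS1,EENS2,Ng11}, see {\cite[Section 3 and Appendix]{Ng14}}]\label{teo:EENS}
The scheme of augmentations of the C-E algebra with a given value of $U$ is the subscheme of $Z_U$ on which $t_i=1$ for all but the first strand of each component. Together with the functions $\lambda_\alpha$ and $\mu_\alpha$, it is an invariant of $L$.
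\end{teo}

In these references the generators of degree $0$ are $a_{ij}=(S_+)_{ij}$ for $i<j$ and $a_{ij}=(S_-)_{ij}m_j^{-1}$ for $i>j$. The equations \eqref{eq:aug} express the vanishing of the differentials of the generators of degree $1$.

\begin{rem}\label{rem:gauge}
The condition $t_i=1$ is only a normalization. For $g\in\T$, let $g^\beta$ be $g$ with its entries permuted by $\beta$. By \eqref{eq:Phi} and \eqref{eq:chain}, the substitution $(S,t)\mapsto(gSg^{-1},gt(g^\beta)^{-1})$ conjugates $X$ and $Y$ by $g$. So it preserves $Z_U$, $\lambda$ and $\mu$, and $Z_U$ is the product of the scheme of augmentations with $(\C^*)^{n-r}$. We work with $Z_U$ from now on.
\end{rem}

Using Markov moves, we assume until Section \ref{sec:ex} that $w_\alpha=0$ for all $\alpha$. Each $n_\alpha$ is then odd.

\section{The duality}\label{sec:duality}

This section contains the proof of Theorem \ref{teo:lag}. We first construct a symplectic manifold $\Gc$, and then two Lagrangians whose fiber product is $Z_U$. This bounds the dimension of $V_L(U)$ from above. An explicit family of augmentations bounds it from below.

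\subsection{The symplectic manifold $\Gc$}
Let
\[
\Gc=\{(X,S,Y)\in GL_n\times\Sc\times GL_n\ :\ XSY\in\Sc\}.
\]
By the Gauss decomposition, $S\mapsto S_+^{-1}S_-$ is an open embedding of $\Sc$ in $GL_n$. If $S'=XSY$, then
\begin{equation}\label{eq:gauss}
(S'_+)^{-1}S'_-=Y^{-1}(S_+^{-1}S_-)Y\qquad\text{and}\qquad X=S'_+Y^{-1}S_+^{-1}.
\end{equation}
So $(S,Y)$ identifies $\Gc$ with an open subset of $\Sc\times GL_n$, and $\Gc$ is smooth of dimension $2n^2$. Up to a finite cover it is the symplectic groupoid of Lu and Weinstein \cite{LW}, see also \cite{Boalch}. We only need the following property, for which we include a proof.

\begin{prop}\label{prop:nondeg}
The form $\Omega$ is nondegenerate on $\Gc$.
\end{prop}
\begin{proof}
Let $S'=XSY$, let $m,m'$ be the diagonals of $S_-,S'_-$, and choose square roots locally. Replace $(X,S,Y)$ by $(X,Sm^{-1/2},m^{1/2}Y(m')^{-1/2})$. By \eqref{eq:add} and Lemma \ref{lem:cocycle} (3), this changes $\Omega$ by multiples of $d\log m_i\wedge d\log m_i$ and $d\log m'_i\wedge d\log m'_i$, which vanish. Now $S$ and $S'$ belong to the group $G^*$ of pairs of an upper and a lower triangular matrix with inverse diagonals.

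Equip $\mathfrak d=\mathfrak{gl}_n\oplus\mathfrak{gl}_n$ with the form $\langle u,v\rangle=\tr(u_-v_-)-\tr(u_+v_+)$. The diagonal $\gf$ and the Lie algebra $\gf^*$ of $G^*$ are complementary isotropic subspaces. To a tangent vector $v$ of $\Gc$ we associate
\[
v_1=X^{-1}\dot X,\qquad v_2=\dot SS^{-1},\qquad v_3=S\dot YY^{-1}S^{-1},\qquad v_4=-X^{-1}\dot S'(S')^{-1}X .
\]
These vectors determine $v$ and have sum zero. They lie in the isotropic subspaces $\gf$, $\gf^*$, $S\gf S^{-1}$ and $X^{-1}\gf^*X$. Any two cyclically consecutive subspaces of this list are complementary, because they are obtained from $\gf$ and $\gf^*$ by conjugation by $1$, $S$, $X^{-1}S'$ or $X^{-1}$. Hence $v\mapsto v_1+v_2$ and $v\mapsto v_1+v_4$ are injective, and so they are isomorphisms onto $\mathfrak d$.

Let $u$ be another tangent vector and $p=u_1+u_2=-u_3-u_4$. We compute
\begin{align*}
\Omega(v,u)&=\langle v_1,u_2\rangle-\langle v_2,u_1\rangle+\langle v_1+v_2,u_3\rangle-\langle v_3,u_1+u_2\rangle\\
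&=\langle v_1,p\rangle-\langle v_2,p\rangle+\langle v_4,p\rangle-\langle v_3,p\rangle
=2\langle v_1+v_4,\,u_1+u_2\rangle ,
\end{align*}
which is a perfect pairing.
\end{proof}

\subsection{Two Lagrangians}
Let $m'$ be the diagonal of $(S\cdot\beta)_-$. Consider the immersion
\[
\iota:\Sc\times\T\to\Gc\times\T^2,\qquad (S,t)\mapsto\big((t\,\Phi^L_\beta(S),\,S,\,\Phi^R_\beta(S)\,t^{-1}),\ t,\ m'\big),
\]
and the form $\omega_n=\sum_id\log t_i\wedge d\log m_i'$ on $\T^2$.

\begin{prop}\label{prop:braid}
The immersion $\iota$ is Lagrangian for $\Omega-2\omega_n$.
\end{prop}
\begin{proof}
The source has half the dimension of the target, so we only have to show that the form pulls back to zero. We first check that $\Omega(\Phi^L_\beta,S,\Phi^R_\beta)=0$. By \eqref{eq:add} it is enough to treat $\beta=\sigma_k$, and by Lemma \ref{lem:cocycle} (3) we may assume that $n=2$. Write $S_+=u$ and $S_-=vm$ with $u$ and $v$ unitriangular, and let $J$ be the transposition matrix. Then $\Phi^L=Jv^{-1}$ and $\Phi^R=u^{-1}J$. The constant outer factors $J$ do not contribute, and Lemma \ref{lem:cocycle} gives
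\[
(v^{-1}|u|u^{-1})=(v^{-1}|1)+(u|u^{-1})=0,\qquad
(v^{-1}|vm|u^{-1})=(v^{-1}|vm)+(m|u^{-1})=0.
\]
By \eqref{eq:add} again, $\iota^*\Omega=\Omega(t,S\cdot\beta,t^{-1})$. By Lemma \ref{lem:cocycle} (3) this equals $(t|m'|t^{-1})-(t|1|t^{-1})=2\omega_n$.
\end{proof}

Let $\Lc_U\subset\Gc$ be the subscheme defined by the equations \eqref{eq:aug}. It does not depend on $\beta$, and
\begin{equation}\label{eq:fiber}
Z_U=\iota^{-1}(\Lc_U\times\T^2).
\end{equation}

\begin{lem}\label{lem:one}
If $U\neq1$, then on $\Gc$ the equation $A=\hA Y$ implies the other two equations in \eqref{eq:aug}, and $\Lc_U$ is smooth of dimension $n^2$.
\end{lem}
\begin{proof}
We argue with points over any commutative $\C$-algebra. The equation $A=\hA Y$ can be written
\[
(U-S_+^{-1}S_-)(1-Y)=U-1 .
\]
So $\hA$ is invertible and $Y$ commutes with $S_+^{-1}S_-$. By \eqref{eq:gauss} we get $XSY=S$. Hence $XAY=A$ and $XA=X\hA Y=\hA$.

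Conversely, assume that $A$ and $\hA$ are invertible and set $X=\hA A^{-1}$, $Y=\hA^{-1}A$. Then $XAY=A$ and $X\hA Y=\hA$. Since $S_\pm$ are linear combinations of $A$ and $\hA$, we have $XSY=S$. Thus $\Lc_U$ projects isomorphically onto the open subset $\det A\det\hA\neq0$ of $\Sc$.
\end{proof}

\begin{prop}\label{prop:closure}
For every $U\in\C^*$, the form $\Omega$ vanishes on the smooth locus of every irreducible subvariety of $\Lc_U$. In particular $\Lc_U$ is Lagrangian for $U\neq1$.
\end{prop}
\begin{proof}
We compute over an algebraic closure of the function field of the subvariety. Since $A$ determines $S$, the equation $A=XAY$ gives $XSY=S$. So $C=S_-S_+^{-1}$ commutes with $X$, and $\hA=XA$ becomes
\begin{equation}\label{eq:curve}
U-C=X(1-C).
\end{equation}
For any invertible $g$, Lemma \ref{lem:cocycle} (1) and (2) give $(X|g|g^{-1}|X^{-1}|g)=0$, and therefore
\begin{equation}\label{eq:conj}
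(X|g|g^{-1}X^{-1}g)=-(g^{-1}|X^{-1}|g).
\end{equation}
We apply this to $g=S_\pm$, for which $g^{-1}X^{-1}g=Y$. As $S_-=CS_+$, the same rules give
\[
(S_-^{-1}|X^{-1}|S_-)=(S_+^{-1}|C^{-1}|X^{-1}|C|S_+)=(C^{-1}|X^{-1}|C)+(S_+^{-1}|X^{-1}|S_+).
\]
Using \eqref{eq:conj} with $g=C$, and then $(C|X)+(CX|X^{-1})=0$, we obtain
\[
\Omega=-(C^{-1}|X^{-1}|C)=(X|C|X^{-1})=(X|C)-(C|X)=2\sum_id\log\xi_i\wedge d\log\gamma_i ,
\]
where $(\xi_i,\gamma_i)$ are the joint eigenvalues of $X$ and $C$. By \eqref{eq:curve} each of these pairs lies on the curve $U-\gamma=\xi(1-\gamma)$. So $\xi_i$ and $\gamma_i$ are algebraically dependent over $\C$, and each term vanishes.
\end{proof}

\begin{rem}
For $U\neq1$, the three propositions show that the self-dual complex of locally free modules over the coordinate ring of $Z_U$
\[
0\to T(\Sc\times\T)\oplus T\Lc_U\to T(\Gc\times\T^2)\oplus T\Gc\to T^*(\Sc\times\T)\oplus T^*\Lc_U\to0
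\]
is acyclic. This is our counterpart of the acyclic cone of the Calabi-Yau map in \cite{Leg}. The summand $T\T^2$ is the boundary term mentioned in the introduction.
\end{rem}

\subsection{A family of augmentations}\label{sec:family}
Take variables $y_1,\dots,y_r$ and set $t_i=y_{\alpha(i)}^{-1}$. By \eqref{eq:lm} we have $\lambda_\alpha=x_\alpha^{-1}$ with
\begin{equation}\label{eq:xy}
x_\alpha=U^{(n_\alpha-1)/2}\,y_\alpha^{n_\alpha}.
\end{equation}
The third equation in \eqref{eq:aug} becomes
\begin{equation}\label{eq:fix}
A_{ij}=y_{\alpha(j)}\big(\hA\,\Phi^R_\beta\big)_{ij},\qquad 1\leq i,j\leq n .
\end{equation}
This is a system of $n^2$ equations in the $n^2$ unknowns $A_{ij}$. At $y=0$ it has the solution $A=0$, and the Jacobian matrix there is the identity. So it has a unique solution $\ep(A_{ij})\in\Z[U][[y]]$ without constant term. By the implicit function theorem this solution converges for small $y$, locally uniformly in $U$. For $U\neq1$ and small $y\in(\C^*)^r$, it defines a point of $Z_U$ by Lemma \ref{lem:one}. For $U=1$ the solution is $A=\hA=0$, which also satisfies \eqref{eq:aug}.

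\begin{proof}[Proof of Theorem \ref{teo:lag}]
On $Z_U$ we have $m_i'=m_i=\mu_{\alpha(i)}$, so $\omega_n$ is the pullback of $\omega$ by \eqref{eq:lm}. By \eqref{eq:fiber} and Propositions \ref{prop:braid} and \ref{prop:closure}, this pullback vanishes at the generic point of every irreducible subvariety of $Z_U$. Each component of $V_L(U)$ is dominated by such a subvariety, so it is isotropic and has dimension at most $r$. In the family above, $\lambda$ fills an open subset of $(\C^*)^r$. Hence $\dim V_L(U)=r$, which proves (1). The points $(\lambda,\mu,U)$ coming from augmentations form a constructible set whose fibers over $U$ all have dimension $r$, so $\dim V_L=r+1$.

For (2), recall that the reduction of a Lagrangian subspace by a coisotropic subspace is always Lagrangian. By Propositions \ref{prop:nondeg} and \ref{prop:closure}, $T\Lc_U\oplus T\T^2$ is coisotropic with reduction $T\T^2$. By Proposition \ref{prop:braid} and \eqref{eq:fiber}, the Zariski tangent space of $Z_U$ therefore maps onto a Lagrangian subspace of $T\T^2$. This subspace lies in the coisotropic subspace where $d\log m'_i$ depends only on $\alpha(i)$, whose reduction map is $(d\log\lambda,d\log\mu)$. So its image in $T(\C^*)^{2r}$ is Lagrangian. Finally, a generically reduced component contains a smooth point, at which $(\lambda,\mu)$ has rank $r$.
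\end{proof}

\section{Colored HOMFLYPT polynomials and higher order terms}\label{sec:quantum}

We now deform the matrices $A$ and $\Phi^R_\beta$ to operators, and show that a trace computing $\Psi$ satisfies a deformation of \eqref{eq:fix}.

\subsection{Operators}
Fix $N\geq1$ and set $a=q^N$, $U=q^{-2N}$. We work over $\Q(q)$ in the ribbon category of finite-dimensional type $1$ modules over $U_q(\mathfrak{gl}_N)$. Let $\br$ be the braiding, $E$ the vector representation and $T=\br_{E,E}$. In this section $\tr$ is the quantum trace, and $\ptr$ is the partial quantum trace over a leftmost factor $E$. We use the following standard facts \cite{RT,AM}.
\begin{itemize}
\item We have $T-T^{-1}=q-q^{-1}$, $\ptr(T^{\pm1})=a^{\pm1}$ and $\tr(1_E)=(a-a^{-1})/(q-q^{-1})$.
\item The symmetric power $B_k\subset E^{\otimes k}$, on which each copy of $T$ acts by $q$, is the image of an idempotent $p_k$, and
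\[
(1-q^{2k+2})\,p_{k+1}=(1\otimes p_k)\big(1-q^2+q(1-q^{2k})\,T\otimes1\big)(1\otimes p_k).
\]
\item On $E\otimes B_k$, the double braiding acts by $q^{2k}$ on the image of $p_{k+1}$ and by $q^{-2}$ on its kernel.
\item $H_k(q^N,q)$ is the quantum trace of $\beta$ on $\bigotimes_iB_{k_{\alpha(i)}}$. Here we use that $w_\alpha=0$.
\end{itemize}

Let $B=\bigoplus_kB_k$. Let $\psi:E\otimes B\to B$ be $p_{k+1}$ on $E\otimes B_k$, and let $\bp:B\to E\otimes B$ be $1-q^{2k}$ times the inclusion on $B_k$. Then $\psi\bp=1-q^{2k}$ on $B_k$, and the facts above read
\begin{equation}\label{eq:basic}
\bp\psi=1-q^2+q(1\otimes\psi)(T\otimes1)(1\otimes\bp),\qquad
1-\bp\psi=q^2\,\br_{B,E}\,\br_{E,B}.
\end{equation}
Let $\Hc=B^{\otimes n}$ and $W_i=B^{\otimes(i-1)}$. We define $\psi_i:E\otimes\Hc\to\Hc$ and $\bp_i:\Hc\to E\otimes\Hc$ by
\[
\psi_i=(1_{W_i}\otimes\psi\otimes1)(\br_{E,W_i}\otimes1),\qquad
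\bp_i=(\br_{E,W_i}^{-1}\otimes1)(1_{W_i}\otimes\bp\otimes1).
\]

\begin{nota}
Let $\Fc$ be the $\Z[q^{\pm1},U^{\pm1}]$-algebra obtained from the free algebra on symbols $A_{ij}$ by inverting the elements $m_i=1-A_{ii}$. It does not depend on $N$. It acts on $\Hc$ by $A_{ij}=\psi_i\bp_j$, so that $m_i$ acts by $q^{2k_i}$ on $B_{k_1}\otimes\dots\otimes B_{k_n}$. We set $\hA_{ij}=UA_{ij}$ for $i<j$, $\hA_{ii}=U-m_i$, and $\hA_{ij}=A_{ij}$ for $i>j$. The \textit{classical limit} of an element of $\Fc$ is the function on $\Sc$ obtained by setting $q=1$ and letting the symbols commute. For an operator $w$ on $\Hc$, we also write $w$ for $1_E\otimes w$.
\end{nota}

\begin{lem}\label{lem:exchange} We have:
\begin{enumerate}
\item $\ptr(\bp_j\psi_i)=a\,q^{\delta_{ij}}\hA_{ij}$.
\item There is an algebra map $\Delta:\Fc\to M_n(\Fc)$, independent of $N$, such that $\Delta(w)\equiv w\cdot1$ modulo $q-1$ and $\bp_jw=\sum_l\Delta(w)_{jl}\,\bp_l$.
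\end{enumerate}
\end{lem}
\begin{proof}
Set $T_{ij}=T^{-1}$, $qT$ or $T$ according as $i<j$, $i=j$ or $i>j$. Then
\begin{equation}\label{eq:exch}
\bp_j\psi_i=(1-q^2)\delta_{ij}+(1\otimes\psi_i)(T_{ij}\otimes1)(1\otimes\bp_j).
\end{equation}
For $i=j$ this is the first identity in \eqref{eq:basic}, conjugated by $\br_{E,W_i}$. For $i<j$, the map $\psi_i$ comes from a morphism $f:E\otimes W_j\to W_j$, and \eqref{eq:exch} follows from the naturality of the braiding:
\[
\br_{E,W_j}^{-1}(f\otimes1_E)=(1_E\otimes f)(T^{-1}\otimes1)(1_E\otimes\br_{E,W_j}^{-1}).
\]
For $i>j$ we use in the same way the morphism $W_i\to E\otimes W_i$ defining $\bp_j$. Taking the partial trace of \eqref{eq:exch} gives $a^{-1}A_{ij}$ for $i<j$ and $aA_{ij}$ for $i>j$. For $i=j$ it gives $-q(a-a^{-1})+qa(1-m_i)=aq(U-m_i)$. This proves (1).

Let $D_{lj}=(1\otimes\bp_j)\bp_l$. We have $(T\otimes1)D_{jj}=qD_{jj}$, and naturality gives $(T\otimes1)D_{jl}=D_{lj}$ for $l<j$. Together with the quadratic relation for $T$, this shows that $(T_{ij}\otimes1)D_{lj}=uD_{jl}+vD_{lj}$ for some $u,v\in\Z[q^{\pm1}]$ with $u(1)=1$ and $v(1)=0$. Composing \eqref{eq:exch} with $\bp_l$, we get
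\[
\bp_jA_{il}=uA_{il}\,\bp_j+\big((1-q^2)\delta_{ij}+vA_{ij}\big)\bp_l .
\]
This defines $\Delta(A_{il})$ for $i\neq l$. The relation $\bp_jm_i=q^{2\delta_{ij}}m_i\bp_j$ defines an invertible diagonal matrix $\Delta(m_i)$. We extend $\Delta$ multiplicatively.
\end{proof}

Let $\sigma_k$ act on $\Hc$ by the braiding of the factors $k$ and $k+1$. Let $\hat\beta$ be the resulting operator for $\beta$, where the first letter of $\beta$ acts first.

\begin{lem}\label{lem:qbraid}
There is a matrix $\Phi\in M_n(\Fc)$, independent of $N$ and with classical limit $\Phi^R_\beta$, such that $\bp_j\hat\beta=\hat\beta\sum_l\Phi_{lj}\bp_l$.
\end{lem}
\begin{proof}
Let $M_i=1-\bp_i\psi_i$, whose inverse is $1+\bp_im_i^{-1}\psi_i$. By naturality and the second identity in \eqref{eq:basic}, the conjugation $w\mapsto\sigma_k^{-1}w\sigma_k$ fixes $\psi_i$ and $\bp_i$ for $i\neq k,k+1$, and sends
\[
\psi_{k+1}\mapsto\psi_k,\quad \bp_{k+1}\mapsto\bp_k,\quad
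\psi_k\mapsto q^2\psi_{k+1}M_k^{-1},\quad \bp_k\mapsto q^{-2}M_k\bp_{k+1}.
\]
So the inverse conjugation sends
\[
\psi_k\mapsto\psi_{k+1},\quad \bp_k\mapsto\bp_{k+1},\quad
\psi_{k+1}\mapsto q^{-2}\psi_kM_{k+1},\quad \bp_{k+1}\mapsto q^2M_{k+1}^{-1}\bp_k .
\]
Expand $M_i^{\pm1}$ in these formulas. The column $(\psi_i)$ is multiplied on the left, and the row $(\bp_j)$ on the right, by matrices over $\Fc$ whose classical limits are the matrices \eqref{eq:Phi}. Hence $A=(\psi_i\bp_j)$ is multiplied on both sides by these matrices, and the $m_i$ are permuted. By \eqref{eq:chain} and induction on the length of $\beta$, we get $\hat\beta^{-1}\bp_j\hat\beta=\sum_l\bp_l\Phi'_{lj}$, where $\Phi'$ has classical limit $\Phi^R_\beta$. We conclude by moving $\Phi'_{lj}$ to the left with Lemma \ref{lem:exchange} (2).
\end{proof}

\subsection{A recursion for the trace}
Let $\Theta$ act on $B_{k_1}\otimes\dots\otimes B_{k_n}$ by $\prod_i(a^{-1}y_{\alpha(i)})^{k_i}$. For $w\in\Fc$ we set
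\[
\langle w\rangle=\tr_\Hc(w\,\Theta\,\hat\beta)\in\Q(q)[[y]].
\]
This makes sense because all three operators preserve the total degree. By \eqref{eq:xy} we have $(a^{-1}y_\alpha)^{n_\alpha}=a^{-1}x_\alpha$, and therefore
\begin{equation}\label{eq:Psi}
\langle1\rangle=\Psi,\qquad\langle m_i\rangle=R_{\alpha(i)}\Psi\qquad\text{at }a=q^N .
\end{equation}
Set $G_{ij}=y_{\alpha(j)}\sum_lq^{\delta_{il}}\Phi_{lj}\hA_{il}$. Its classical limit is the right-hand side of \eqref{eq:fix}.

\begin{prop}\label{prop:loop}
There is a linear map $\tau:\Fc\to\Z[q^{\pm1},U^{\pm1}][[y]]$ such that $\langle w\rangle=\tau(w)\langle1\rangle$ for every $N$. Extended linearly in $y$, it satisfies
\begin{equation}\label{eq:loop}
\tau(A_{ij}w)=\sum_p\tau\big(G_{ip}\,\Delta(w)_{jp}\big).
\end{equation}
\end{prop}
\begin{proof}
We move $\bp_j$ once around the trace. Since $\bp_p\Theta=a^{-1}y_{\alpha(p)}\Theta\bp_p$, Lemmas \ref{lem:exchange} and \ref{lem:qbraid} give
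\begin{align*}
\langle A_{ij}w\rangle&=\tr_\Hc\big(\psi_i\bp_jw\,\Theta\hat\beta\big)
=\sum_{p,l}a^{-1}y_{\alpha(p)}\tr_\Hc\big(\psi_i\,\Delta(w)_{jp}\Theta\hat\beta\,\Phi_{lp}\,\bp_l\big)\\
&=\sum_{p,l}a^{-1}y_{\alpha(p)}\tr_\Hc\big(\ptr(\bp_l\psi_i)\,\Delta(w)_{jp}\Theta\hat\beta\,\Phi_{lp}\big)
=\sum_p\big\langle G_{ip}\Delta(w)_{jp}\big\rangle .
\end{align*}
As $m_i^{-1}=1+A_{ii}m_i^{-1}$, every element of $\Fc$ is a scalar plus a sum of terms $A_{ij}w$. Each $G_{ip}$ is divisible by a variable $y_\alpha$. Iterating the identity above thus produces a series $\tau(w)$, independent of $N$, with $\langle w\rangle=\tau(w)\langle1\rangle$. A Laurent polynomial in $q$ and $U$ is determined by its values at $U=q^{-2N}$, $N\geq1$. So $\tau(w)$ is unique, and $\tau$ is linear and satisfies \eqref{eq:loop}.
\end{proof}

\subsection{The expansion at $q=1$}
Set $\hbar=q-1$ and $\Oc=\Q[U^{\pm1}][[y]]$. Let $\Fc_\Oc$ be obtained from $\Fc$ by extending scalars to $\Oc[[\hbar]]$, and extend $\Delta$ and $\tau$ linearly. The solution of Section \ref{sec:family} defines a ring map $\ep:\Fc_\Oc\to\Oc$ with $\ep(\hbar)=0$. Let $\nf$ be its kernel and $b_{ij}=A_{ij}-\ep(A_{ij})$. Since $m_i^{-1}-\ep(m_i)^{-1}=b_{ii}m_i^{-1}\ep(m_i)^{-1}$, the elements $\hbar$ and $b_{ij}$ generate $\nf$ as a right ideal.

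\begin{lem}\label{lem:order}
For all $d\geq0$ we have $\tau(\nf^d)\subset\hbar^{\lceil d/2\rceil}\Oc[[\hbar]]$. In particular $\tau\equiv\ep$ modulo $\hbar$.
\end{lem}
\begin{proof}
Let $I_d=\tau(\nf^d)$, where $\nf^d=\Fc_\Oc$ for $d\leq0$. By \eqref{eq:fix} we have $\ep(G_{ij})=\ep(A_{ij})$, so \eqref{eq:loop} can be written
\begin{equation}\label{eq:loop2}
\tau(b_{ij}w)=\tau\big((G_{ij}-\ep(G_{ij}))w\big)+\sum_p\tau\big(G_{ip}(\Delta(w)_{jp}-\delta_{jp}w)\big).
\end{equation}
Let $d\geq1$ and $w\in\nf^{d-1}$. The first term on the right lies in $y_{\alpha(j)}I_d$. The map $\Delta$ is multiplicative, $\Delta(u)\equiv u\cdot1$ modulo $\hbar$ for all $u$, and $\hbar\in\nf$. Hence $\Delta(w)-w\cdot1$ has entries in $\hbar\,\nf^{d-2}$, and the second term lies in $\hbar I_{d-2}$. So does $\tau(\hbar w)$. We obtain
\[
I_d\subset(y_1,\dots,y_r)I_d+\hbar I_{d-2}.
\]
By induction on $d$, we get $I_d\subset(y_1,\dots,y_r)^e+(\hbar^{\lceil d/2\rceil})$ for every $e$, which proves the lemma.
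\end{proof}

Let $F$ be the subfield of the fraction field of $\Oc$ generated by $U$, the $y_\alpha$ and the $\ep(A_{ij})$. The Jacobian matrix of \eqref{eq:fix} is invertible at $\ep$, so $F$ is a finite extension of $\Q(U,y)$, and hence of $\Q(U,x)$.

\begin{lem}\label{lem:alg}
We have $\tau(\Fc)\subset F[[\hbar]]$.
\end{lem}
\begin{proof}
Let $F_0=F\cap\Oc$, and define $\Fc_0$ and $\nf_0$ as above with $F_0$ in place of $\Oc$. Modulo $\hbar\Fc_0+\nf_0^2$, the elements $e_{ij}=A_{ij}-G_{ij}$ are obtained from the $b_{ij}$ by the Jacobian matrix of \eqref{eq:fix}. This matrix has entries in $F_0$ and equals the identity at $y=0$, so it is invertible over $F_0$. Therefore $\nf_0^d\subset\sum e_{ij}\Fc_0+\hbar\Fc_0+\nf_0^{d+1}$ for $d\geq1$, and
\[
\Fc_0=F_0+\sum e_{ij}\Fc_0+\hbar\Fc_0+\nf_0^{2g}\qquad\text{for all }g\geq1 .
\]
By \eqref{eq:loop2} we have $\tau(e_{ij}\Fc_0)\subset\hbar\,\tau(\Fc_0)$. Together with Lemma \ref{lem:order}, this gives
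\[
\tau(\Fc_0)\subset F_0+\hbar\,\tau(\Fc_0)+\hbar^g\Oc[[\hbar]].
\]
Iterating $g$ times shows that the first $g$ coefficients of any element of $\tau(\Fc_0)$ lie in $F_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:branch}]
By \eqref{eq:Psi} and Proposition \ref{prop:loop}, $R_{\alpha(i)}=\tau(m_i)$ at $a=q^N$ for all $N$, and hence identically in $a$. The left-hand side is a series in $x$, so \eqref{eq:xy} shows that it lies in $\Z[q^{\pm1},U^{\pm1}][[x]]$. By Lemma \ref{lem:order}, its value at $q=1$ is $\ep(m_i)$. So the parametrization in the statement is the family of Section \ref{sec:family}. Its Zariski closure is irreducible of dimension at least $r+1$. By Theorem \ref{teo:lag} it is a component of $V_L$. The last assertion is Lemma \ref{lem:alg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:knot}]
Write $R=R_1$ and $\rho=R|_{q=1}$. Since $H_1=\frac{a-a^{-1}}{q-q^{-1}}P_K$, we have
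\begin{equation}\label{eq:first}
\rho=1+(1-U)P_K(U^{-1/2},1)\,x+O(x^2).
\end{equation}
In particular $\rho\neq1$, because $P_K(1,1)=1$. Note also that $\hat\mu^j\Psi/\Psi=\prod_{i=0}^{j-1}R(q^{2i}x)$ is regular at $q=1$, with value $\rho^j$.

(1) The series $\mathcal D\Psi$ is a linear combination of $x^{-1},\dots,x^{-d}$ for some $d$. So $\prod_{j=1}^d(1-q^{2j}\hat\mu)\,\mathcal D$ annihilates $\Psi$. Dividing by $\Psi$ and setting $q=1$ gives $(1-\rho)^d\,\mathcal D|_{q=1}(x^{-1},\rho)=0$. Thus $\mathcal D|_{q=1}$ vanishes on a Zariski dense subset of $\{\Aug^0_K=0\}$.

(2) Let $\Bbbk=\Q(U,x)$. The finite extension $F$ of $\Bbbk$ is stable under $x\partial_x$, so Taylor expansion defines an operator $\nabla f=R\cdot f(q^2x)$ on $F[[\hbar]]$. It satisfies $\nabla^j1=\hat\mu^j\Psi/\Psi$. Let $M$ be the $\Bbbk[[\hbar]]$-span of the $\nabla^j1$. It is a submodule of a free module of finite rank, so it is free of some rank $d$. It is stable under $\nabla$, which acts $\Bbbk$-linearly on $M/\hbar M$ with cyclic vector $1$.

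Let $\chi$ be the minimal polynomial of $\rho$ over $\Bbbk$. It equals $\Aug^0_K(x^{-1},\mu,U)$ up to a factor independent of $\mu$. The operator $\chi(\nabla)$ maps $F[[\hbar]]$ into $\hbar F[[\hbar]]$, so for large $e$ we have
\[
\chi(\nabla)^eM\subset M\cap\hbar^eF[[\hbar]]\subset\hbar M .
\]
Hence the minimal polynomial of $\nabla$ on $M/\hbar M$, which has degree $d$, is a power of $\chi$. By Nakayama's lemma, $1,\nabla1,\dots,\nabla^{d-1}1$ is a basis of $M$. Expressing $\nabla^d1$ in this basis gives the operator $\mathcal D$.

(3) We use a symmetry of $V_K$ due to Ng \cite{Ng11}, which we check in our notation. Let $(S,t)\in Z_U$ with $U\neq1$, and set
\[
S^\dagger=(\mu^{-1}S_-^{\top},\,U\mu^{-1}S_+^{\top}),\qquad t^\dagger=Ut^{-1}.
\]
By \eqref{eq:Phi} and \eqref{eq:chain} we have $\Phi^R_\beta(S^\dagger)=\Phi^L_\beta(S)^\top$, so $Y^\dagger=U^{-1}X^\top$. Moreover $A^\dagger=-\mu^{-1}\hA^\top$ and $\hA^\dagger=-U\mu^{-1}A^\top$. Thus $\hA=XA$ gives $A^\dagger=\hA^\dagger Y^\dagger$, and $(S^\dagger,t^\dagger)\in Z_U$ by Lemma \ref{lem:one}. By \eqref{eq:lm}, its image is $(U/\lambda,U/\mu)$. Applied to the family of Theorem \ref{teo:branch}, this symmetry gives the branch $\mu=U/\rho(\lambda/U)$, and we conclude by \eqref{eq:first}.
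\end{proof}

\section{Examples: the unknot, the Hopf link and the trefoil}\label{sec:ex}

These varieties are known \cite{Ng14,AENV}. We recompute what is needed to illustrate the theorems and to check the conventions.

For the unknot we take $n=1$. The equations \eqref{eq:aug} give $\Aug=U-\lambda-\mu+\lambda\mu$. Equation \eqref{eq:loop} with $w=1$ reads $1-R=qx(U-R)$, so
\[
R=\frac{1-qUx}{1-qx}.
\]
This agrees with the quantum dimensions $H_k=\prod_{j=1}^k\frac{aq^{j-1}-a^{-1}q^{1-j}}{q^j-q^{-j}}$.

For $n=2$, write $b=A_{12}$ and $c=-A_{21}m_1^{-1}$. For the Hopf link $\beta=\sigma_1^2$, the equation $\hA=XA$ becomes
\begin{align*}
U-\mu_1&=\lambda_1(1-\mu_1-\mu_1\mu_2^{-1}bc),& Ub&=\lambda_1b\big(1+\mu_1\mu_2^{-1}(1-\mu_2-bc)\big),\\
\mu_1c&=\lambda_2c,& U-\mu_2&=\lambda_2(1-\mu_2-bc).
\end{align*}
The solutions with $bc=0$ give the product of two unknot curves, which is the component of Theorem \ref{teo:branch}. Those with $bc\neq0$ give $\{\lambda_1=\mu_2,\ \lambda_2=\mu_1\}$. Both are Lagrangian.

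For the right-handed trefoil $\beta=\sigma_1^3$ we have
\[
\Phi^R_\beta=\begin{pmatrix}b^2c-2b&1-bc\\1-bc&c\end{pmatrix}.
\]
Solving \eqref{eq:fix} to lowest order gives $b\sim(U-1)y$, $c\sim(1-U)y$ and $1-\mu\sim(U-1)(2-U)y^2$. Here the writhe is $3$, so \eqref{eq:lm} reads $y^{-2}=\lambda\mu^3U^{-1}$. We get
\[
\mu=1+(1-U)(2U-U^2)\lambda^{-1}+O(\lambda^{-2}),
\]
in agreement with \eqref{eq:first} and $P_K(a,1)=2a^{-2}-a^{-4}$.

\end{document}
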